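# An upper bound on the size of caps over arbitrary finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ there is an $n_0$ such that, for all $n\ge n_0$ and all prime powers $q>2$, a cap of $\mathrm{PG}(n,q)$ has fewer than $q^{n-k}$ points. In particular, a conjecture of Ihringer and Verstraëte holds in every sufficiently large dimension. More generally, once $n$ is large in terms of $k$ and $\varepsilon$, any $q^{n-k}$ points of $\mathbf F_q^n$ contain collinear triples of all but at most $q^{\varepsilon}$ ratios.

## Introduction

A *cap* is a set of points of which no three are collinear. Estimating the largest size $m_2(n,q)$ of a cap of $\mathrm{PG}(n,q)$ is one of the oldest problems of finite geometry. It amounts to finding the longest linear codes of minimum distance four with given redundancy. We refer to [3, 8] for surveys.

Projection from a point of the cap gives $m_2(n,q)=O(q^{n-1})$, and conics and elliptic quadrics show that this is the right order for $n=2,3$. In higher dimensions, product constructions going back to Segre give caps of about $q^{2n/3}$ points.

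The problem has been studied in two regimes. For a fixed field and large $n$, Fourier analysis was used by Meshulam [14] and by Bateman and Katz [1]. The polynomial method of Croot, Lev and Pach [5] and Ellenberg and Gijswijt [7], in the form given in [4], then bounded affine caps by
$$3q^{(1-c/p)n},$$
where $p$ is the characteristic and $c>0$ is absolute. The saving in the exponent obtained by this method tends to zero as $p$ grows.

For fixed $n$ and large $q$, the bounds collected in [8] all have order $q^{n-1}$. Ihringer and Verstraëte [10, Conjecture 6.1] conjectured that $m_2(n,q)=O(q^{n-1-\varepsilon})$ for some $\varepsilon>0$, which of course requires $n\geq4$.

We prove that $n-\log_q m_2(n,q)$ tends to infinity with $n$, uniformly in $q>2$. Neither the characteristic nor the degree of $\mathbf F_q$ over its prime field is restricted. The threshold for $n$ is not explicit, and the conjecture remains open in small dimensions.

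The proof is a density increment argument with an analytic part and an algebraic part. The analytic part follows the idea of [1] that a critical Fourier spectrum must have additive structure. The algebraic part shows that a structured set is independent of most of its dilates, up to subspaces of bounded dimension. Fields of large degree over $\mathbf F_p$ have many additive subgroups which are far from being subspaces, and these are treated through the Frobenius map. The last section discusses sharpness.

## 1. Notation and definitions

### 1.1. Ratios

Let $\mathbf F=\mathbf F_q$ have characteristic $p$, with $q>2$. For $\lambda\in\mathbf F\setminus\{0,-1\}$ put $\lambda'=-1-\lambda$. A set $A\subseteq\mathbf F^n$ *avoids the ratio* $\lambda$ if
$$x+\lambda y+\lambda' z=0$$
has no solution in $A$ other than $x=y=z$. Thus $A$ is a cap exactly when it avoids all $q-2$ ratios. If $A$ avoids $\lambda$, it also avoids $1/\lambda$.

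### 1.2. Fourier transform

Fix a nontrivial additive character of $\mathbf F$, and let $e_\xi(x)$ be its value at $\xi\cdot x$. We use averages in $x$ and sums in $\xi$, so that $\hat f(\xi)=\mathbb E f\overline{e_\xi}$. The *spectrum* of $f$ is the support of $\hat f$.

For a nonnegative function $w$ of the frequencies, put
$$\|w\|_{(k)}=\|w^{*k}\|_2^{1/k}=\Big\|\sum_\xi w(\xi)e_\xi\Big\|_{2k}.$$
This is nondecreasing in $k$, and makes sense in any finite abelian group. By Hölder's inequality,
$$\|w*u\|_2\le|\operatorname{supp}u|^{1/2k}\,\|w\|_{(k)}\|u\|_2.\tag{1}$$
For $u\ge0$ with $\|u\|_2=1$, we write $\varphi_u(d)=\sum_yu(y)u(y+d)$.

### 1.3. Sumsets and entropy

For an integer $j\geq 0$, the set $jH$ is the $j$-fold sumset of $H$. Entropy and mutual information are denoted by $\mathsf H$ and $\mathsf I$.

## 2. The affine case

Our main result is the following. It is proved in Section 4.

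**Theorem 2.1.** *For all $k\ge1$ and $0<\varepsilon\le1$ there is $n_0(k,\varepsilon)$ with the following property. If $q>2$ is a prime power, $n\ge n_0(k,\varepsilon)$, and $A\subseteq\mathbf F_q^n$ has at least $q^{n-k}$ points, then $A$ avoids fewer than $(q-2)^\varepsilon$ ratios.*

The case $\varepsilon=1$ reads as follows.

**Corollary 2.2.** *For $q>2$ and $n\ge n_0(k,1)$, every cap of $\mathbf F_q^n$ has fewer than $q^{n-k}$ points.*

## 3. The projective case

**Theorem 3.1.** *For every prime power $q>2$ and every $n\ge n_0(k+1,1)$,*
$$m_2(n,q)<q^{n-k}.$$

*Proof.* By averaging, some hyperplane contains at most half of the points of a given cap. The other points form an affine cap, so the cap has fewer than $2q^{n-k-1}$ points. ∎

**Corollary 3.2.** *The conjecture of Ihringer and Verstraëte holds in all sufficiently large dimensions, with any prescribed value of $\varepsilon$.*

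**Remark 3.3.** Equivalently, for every $k$, a nonbinary linear code of minimum distance at least four and large enough redundancy $r$ has length less than $q^{r-k}$. The threshold for $r$ does not depend on $q$.

## 4. The proof

### 4.1. Reduction to large characteristic

We use [4, Theorem A]. There is an absolute $c>0$ such that, if triples $(x_i,y_i,z_i)_{i\le M}$ in a finite $\mathbf F_p$-vector space $G$ satisfy $x_i+y_j+z_l=0\iff i=j=l$, then $M\le3|G|^{1-c/p}$. Apply this to the triples $(x,\lambda x,\lambda'x)$, $x\in A$. A set avoiding even one ratio then has at most $3q^{(1-c/p)n}$ points. This proves Theorem 2.1 when $p$ is bounded.

If the theorem holds over a field in one dimension, it holds over that field in all larger dimensions, by passing to a densest affine subspace.

Suppose therefore that the theorem fails for some $k,\varepsilon$. For each $n$ there is then a counterexample $A\subseteq\mathbf F^n$ with $p\ge n^n$. Let $\Lambda$ be its set of avoided ratios, and put
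$$L=|\Lambda|,\qquad \ell=\log_pL.$$
We have $L\to\infty$ and $L\le q\le L^{O(1)}$. In particular $\ell$ is bounded away from zero. The density of $A$ is at least $L^{-a}$ for a constant $a\ge1$. The letters $k,\varepsilon$ are free for other uses from now on.

**Conventions.** Fix a nonprincipal ultrafilter on the indices $n$. Limits and assertions are understood along it. The exponents $\varepsilon,\delta,\eta,\kappa,\gamma$ do not depend on $n$.

A quantity is *bounded* if it is $O(1)$, and *polynomial* if it is at most $L^{O(1)}$. We write $X\lesssim Y$ if $X\le L^\varepsilon Y$ for every fixed $\varepsilon>0$. Thus $n\lesssim1$ and $\log L\lesssim1$. Entropies are taken in base $L$.

A family of sets is said to have a property if every sequence of its members, one for each $n$, has it. An estimate valid for all such sequences is uniform over the family, as one sees by selecting the worst member for each $n$. In greedy constructions we always minimise the parameter that is required to be bounded. The same remark then bounds it uniformly over all steps.

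For $w\ge0$ with polynomial support and $L^{-O(1)}\le\max w\le L^{O(1)}$, define
$$\rho(w)=L^r,\qquad r=\sup_k\lim\log_L\|w\|_{(k)}.$$
By (1), $\|w*u\|_2\lesssim\rho(w)\|u\|_2$ whenever $u$ has polynomial support.

### 4.2. Amenable sets

**Definition 4.1.** A set $H$ of polynomial size is *$\varepsilon$-amenable* if there is a bounded $k$ such that $\|\pi\|_{(k)}\ge L^{-\varepsilon}$ for every probability measure $\pi$ on $H$. It is *amenable* if this holds for every $\varepsilon>0$.

Both properties pass to subsets and translates.

**Lemma 4.2.**

1. *If a random $u$ with polynomial support satisfies $\mathbb E\varphi_u\ge L^{-\varepsilon}$ on $H$, then $H$ is $2\varepsilon$-amenable.*
2. *If $H$ is amenable, such a random $u$ exists for every $\varepsilon>0$, with support in $j(H\cup\{0\})$ for a bounded $j$.*
3. *Subgroups of polynomial size are amenable. Images of amenable sets under additive maps are amenable, as are products, sums and unions of boundedly many amenable sets.*
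4. *If $B$ is amenable, $k$ is bounded and $\pi$ is a probability measure with polynomial support, then $\pi^{*k}(B)\lesssim\rho(\pi)^k$.*

*Proof.* For (1), note that $\mathbb E\langle\pi*u,u\rangle\ge L^{-\varepsilon}$ for every $\pi$ on $H$, and apply inequality (1).

For (2), suppose that $\|\pi^{*k}\|_2\ge L^{-\varepsilon k/2}$. Then one of the unit vectors $v=\pi^{*i}/\|\pi^{*i}\|_2$, $0\le i<k$, satisfies $\|\pi*v\|_2\ge L^{-\varepsilon/2}$. Normalising $v+\pi*v/\|\pi*v\|_2$ gives $u$ with $\sum\pi\varphi_u\ge L^{-\varepsilon/2}/4$. This holds for every $\pi$ on $H$, so the minimax theorem gives (2).

For (3), treat a subgroup by taking $u$ constant on it. Pushing forward by an additive map does not decrease $\|\pi^{*k}\|_2$, which treats images. Products follow from (1) and (2) using $u\otimes u'$. Since $\varphi_u(0)=1$, we may also adjoin $0$. Sums and unions follow.

For (4), take $u$ as in (2) for $B$. Then $\pi^{*k}(B)\le L^\varepsilon\,\mathbb E\langle\pi^{*k}*u,u\rangle\lesssim L^\varepsilon\rho(\pi)^k$. ∎

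### 4.3. Sets with large energy

The closest result to the next lemma is due to Leng and Milićević [13], who obtain a subspace in place of $H$ when $p$ is fixed. The passage from an exchangeable tuple to an almost independent pair also occurs in their work. Conditionally independent copies are used as in [18].

**Lemma 4.3.** *Let $X$ be a nonempty set of polynomial size and $0<\varepsilon<1$. There is an $\varepsilon$-amenable set $H$ such that*
$$\#\{(x,x')\in X^2:x-x'\in H\}\gtrsim L^{-\varepsilon}\rho(1_X)^2.$$

*Proof.* Write $\rho(1_X)=L^r$ and let $\eta>0$ be small. We omit terms $o(1)$ in entropy inequalities.

Let $\mathbf x\in X^s$ be random with sum $R$, where $s$ is bounded, and let $Z$ have polynomial support. Writing $P_Z$ for the law of $Z$, Jensen's inequality gives
$$L^{(\mathsf H(\mathbf x|Z)+\mathsf H(\mathbf x|Z+R))/2}\le\big\langle1_X^{*s}*\sqrt{P_Z},\sqrt{P_{Z+R}}\big\rangle.$$
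Hence
$$\mathsf H(\mathbf x|Z)+\mathsf H(\mathbf x|Z+R)\le2sr.\tag{2}$$

*An exchangeable tuple.* Let $(x_1,\dots,x_k)$ be the left half of a uniformly random solution of $\sum x_i=\sum x_i'$ in $X$, and let $S$ be its sum. Put
$$\alpha_j=\mathsf H(x_j|x_{<j}),\qquad\beta_j=\mathsf H(x_j|S,x_{>j}).$$
By exchangeability, $\alpha_j$ is nonincreasing and $\beta_j$ is nondecreasing. Applying (2) to $x_j$ and $Z=x_1+\dots+x_{j-1}$ gives $\alpha_j+\beta_j\le2r$. On the other hand, the average of $\alpha_j+\beta_j$ is $2\log_L\|1_X\|_{(k)}$, which is as close to $2r$ as we wish.

Fix an integer $i_0>\eta^{-1}\log_L|X|$. For a large bounded $k$, each interval $(k8^{-i},2k8^{-i}]$ with $1\le i\le i_0$ contains an index $J$ with $\alpha_J+\beta_J\ge2r-\eta$. The corresponding intervals $[J,3J]$ are disjoint. So one of these indices satisfies
$$\alpha_J+\beta_J\ge2r-\eta,\qquad\alpha_J-\alpha_{3J}\le\eta.$$

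From now on everything is conditional on $T=(x_1,\dots,x_J)$. Put $Z_0=x_{J+1}+\dots+x_{2J-1}$, $\alpha=\alpha_{J+1}$ and $\beta=\mathsf H(x_{2J}|Z_0+x_{2J})$. Then
$$\mathsf I(x_{2J};Z_0)\le\eta,\qquad\beta\ge\beta_J,\qquad\alpha+\beta\ge2r-2\eta.$$
For the middle inequality, note that $Z_0+x_{2J}$ is determined by $S$ and the $x_i$ with $i\notin(J,2J]$.

*Independent noise.* Let $s=2J$, and relabel $(x_{J+1},\dots,x_{3J})$ as $\mathbf y=(y_1,\dots,y_s)$, with sum $R$. Given $\mathbf y$, draw $Z_1,\dots,Z_s$ independently, with $Z_i$ depending on $y_i$ as $Z_0$ depends on $x_{2J}$. Put $C_i=Z_i+y_i$ and $\mathbf C=(C_i)$. Then
$$\mathsf H(\mathbf y)\ge s(\alpha-\eta),\qquad\mathsf I\big(\mathbf y;\textstyle\sum Z_i\big)\le s\eta,\qquad\mathsf I(\mathbf y;\mathbf C)\le s(\alpha-\beta).$$
By (2), $\mathsf I(\mathbf y;\sum C_i)\ge s(\alpha-\beta-5\eta)$. Also $\mathsf I(\mathbf y;\sum C_i|R)=\mathsf I(\mathbf y;\sum Z_i|R)\le s\eta$. Therefore $\mathsf I(R;\mathbf C)\ge s(\alpha-\beta-6\eta)$, and so
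$$\mathsf I(\mathbf y;\mathbf C|R)\le6s\eta.$$
By the chain rule there is $i\le J$ such that, with $R'=(R,y_{<i})$, we have $\mathsf I(y_i;C_i|R')\le12\eta$. Moreover $\mathsf H(y_i|R')\ge\beta_{s-i+1}\ge\beta_J$.

*The set $H$.* Write $y,Z,C$ for $y_i,Z_i,C_i$. Let $y'$ be a conditionally independent copy of $y$ given $(R',C)$. The variable $Z'=C-y'=Z+y-y'$ has the same law as $Z$. We have
$$\mathsf H(y,y')\ge\alpha+\beta_J-12\eta\ge2r-14\eta,$$
$$\mathsf I(Z';y,y')=\mathsf I(Z;y,y')\le\mathsf I(Z;R',y)+\mathsf I(y';C|R')\le13\eta.$$
For $u=\sqrt{P_Z}$, Jensen's inequality gives
$$\mathbb E\log_L\varphi_u(y-y')\ge-\tfrac12\big(\mathsf I(Z;y,y')+\mathsf I(Z';y,y')\big)\ge-13\eta.$$
A second application shows that, for any fixed $N$ and some value of $T$,
$$\sum_{x,x'\in X}\varphi_u(x-x')^N\gtrsim L^{2r-14\eta-13N\eta}.$$
Choose $N$ with $|X|^2L^{-N\varepsilon/2}\le L^{-2}$, and then $\eta$ with $(14+13N)\eta<\varepsilon$. The set $H=\{\varphi_u\ge L^{-\varepsilon/2}\}$ has the required properties, by Lemma 4.2(1). ∎

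**Lemma 4.4.** *For a family $(D_i)$ of $\varepsilon$-amenable sets, there is a family of amenable subsets $D_i'\subseteq D_i$ with $|D_i'|\ge L^{-6\varepsilon}|D_i|$.*

*Proof.* We have $\rho(1_{D_i})\gtrsim L^{-\varepsilon}|D_i|$. By Lemma 4.3, a translate of an $\varepsilon/2$-amenable set contains at least $L^{-3\varepsilon}|D_i|$ points of $D_i$. Repeat inside this subset with $\varepsilon/2,\varepsilon/4,\dots$, each time choosing a subset of the required size with the least $k$ in Definition 4.1. For each $n$ and $i$ these nested finite sets stabilise. Take $D_i'$ to be their intersection. ∎

**Proposition 4.5.** *For $w$ as in §4.1 and $\varepsilon>0$, there is an amenable set $H$ with*
$$\sum_{x-x'\in H}w(x)w(x')\gtrsim L^{-\varepsilon}\rho(w)^2.$$

*Proof.* Fix a large $k$ and split $w$ into dyadic levels. The triangle inequality for $\|\cdot\|_{(k)}$ reduces us to $w=1_X$. Apply Lemma 4.3 with a much smaller $\varepsilon$. Retain a dyadic class of differences according to their number of representations, and apply Lemma 4.4 to that class. ∎

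### 4.4. Relations in a subgroup

In §§4.4–4.6, let $f_1,\dots,f_s\in\mathbf F[t_1,\dots,t_d]$ be linearly independent, with $s$, $d$ and their degrees bounded. For $\zeta=(\zeta_1,\dots,\zeta_s)\in E:=(\mathbf F^n)^s$, put
$$\zeta(t)=\sum_if_i(t)\zeta_i.$$
We use the Schwartz–Zippel lemma with multiplicities [6]: the mean order of vanishing on $\Lambda^d$ of a nonzero polynomial $\Delta$ is at most $\deg\Delta/L$.

**Lemma 4.6.** *Let $S\subseteq E$ be an additive subgroup of polynomial size. There is an $\mathbf F$-subspace $W\subseteq\mathbf F^n$ of bounded dimension such that, for all but a proportion $L^{-3/4}$ of $\lambda\in\Lambda^d$, every $\zeta\in S$ with $\zeta(\lambda)=0$ lies in $W^s$.*

*Proof.* Let $|S|\le L^C$ with $C$ an integer. If $\ell<20$, then $S$ has boundedly many generators and there is nothing to prove. Otherwise put $k=\lfloor\ell/20\rfloor$.

The space $V=\operatorname{Hom}_{\mathbf F_p}(S,\overline{\mathbf F})$ has dimension at most $C\ell$ and contains the coordinate functions $\zeta_{ij}$. Let $V_0$ be their span. For $l\in\mathbf Z$, a superscript $[l]$ denotes the $l$-th iterate of Frobenius, acting on the values of a function or the coefficients of a polynomial. For $\tau\in\overline{\mathbf F}^d$, put
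$$R_l(\tau)=\operatorname{span}\Big\{\sum_if_i^{[l]}(\tau)\,\zeta_{ij}^{[l]}:1\le j\le n\Big\}\subseteq V.$$

Let $I$ be an interval of integers and let the $\tau_l$ be independent and generic. Frobenius is a semilinear bijection of $V$ taking $R_l(\tau)$ to $R_{l+1}(\tau^{[1]})$. So the dimension of $\sum_{l\in I}R_l(\tau_l)$ is a function $g(|I|)$. By submodularity of dimension, $g$ is concave. Hence
$$g(k+1)-g(k)\le C\ell/(k+1)\le20C.$$
Put $R^+=\sum_{l=1}^kR_l(\tau_l)$ and $R^-=\sum_{l=-k}^{-1}R_l(\tau_l)$. Since the $f_i$ are independent, $V_0$ is the sum of $s$ generic spaces $R_0(\tau)$. Therefore $V_0\cap R^\pm$ has codimension at most $J=20Cs$ in $V_0$. Let $U^\pm\subseteq V_0^*$ be its annihilator, so that $\dim U^\pm\le J$.

The spaces $U^+$ and $U^-$ depend on disjoint sets of variables. Take independent generic copies $U_1^+,U_2^+,\dots$ of $U^+$. The dimension of $\sum_{i\le j}(U_i^+\cap U^-)$ is at most $J$. By symmetry, once it fails to increase with $j$ it never increases again. Thus, generically,
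$$U^+\cap U^-\subseteq U_1^++\dots+U_J^+.$$
Fix general values of these $J$ copies, and let $V_1\subseteq V_0$ be the annihilator of their sum. Then $V_1$ is a fixed subspace of codimension at most $J^2$ in $V_0$, and $V_1\subseteq R^++R^-$ for generic $(\tau_l)$.

Let $\Delta$ be a nonzero minor of maximal size in the matrix of generators of $R^++R^-$. The inclusion $V_1\subseteq R^++R^-$ holds wherever $\Delta\ne0$. The degree of $\Delta$ in each $\tau_l$ is $O(n)$, hence less than $p$.

Now substitute $\tau_l=\lambda^{[l]}$. By uniqueness of expansions in base $p$, the minor becomes a nonzero polynomial in $\lambda^{[-k]}$ of degree less than $p^{2k+1}\le L^{3/20}$. It vanishes for a proportion at most $L^{-3/4}$ of $\lambda\in\Lambda^d$.

For any other $\lambda$, suppose that $\zeta\in S$ and $\zeta(\lambda)=0$. Evaluation at $\zeta$ kills every $R_l(\lambda^{[l]})$, so it kills $V_1$. The elements of $S$ killing $V_1$ span an $\mathbf F$-space of dimension at most $J^2$. Let $W$ be the span of their components. ∎

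### 4.5. Curves through an amenable set

Put $D=\lceil L^{1/8}\rceil$. Let $K$ be an algebraic closure of $\mathbf F(t)$, and let $2\le N\lesssim1$. A finite set $Y\subseteq K^N$ is *poor* if every irreducible curve $\mathcal C$ satisfies
$$\sum_{y\in Y}\operatorname{mult}_y\mathcal C\le D\deg\mathcal C.$$
Part (1) below uses the Frobenius argument familiar from [9, 15]. The stabiliser argument in (2) is of the kind used in zero estimates [16].

**Lemma 4.7.**

1. *A union of two poor sets imposes independent conditions on polynomials of degree at most $N(2D+1)$.*
2. *An amenable set which is not poor has $D$ points in an affine subspace of dimension $O(\ell)$.*

*Proof.* (1) Let $Y$ be the union and $y\in Y$. Blow up $\mathbf P^N$ at $Y\setminus\{y\}$, and let $\mathcal H$ be the hyperplane class and $\mathcal E$ the exceptional divisor. By hypothesis $2D\mathcal H-\mathcal E$ is nef, while $M\mathcal H-\mathcal E$ is ample for large $M$. The sum of a nef and an ample class is ample [12, §1.4], so $(2D+1)\mathcal H-\mathcal E$ is ample.

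For a large power $Q$ of $p$, there is thus a polynomial $G$ of degree at most $NQ(2D+1)$ with $G(y)\ne0$ and with order at least $NQ$ at every other $y'\in Y$. Write
$$G=\sum_{0\le\nu_i<Q}(x-y)^\nu G_\nu^Q.$$
Since $G$ lies in the ideal generated by the $(x_i-y_i')^Q$, every $G_\nu$ vanishes at $y'$. Also $G_0(y)\ne0$ and $\deg G_0\le N(2D+1)$.

(2) Let $\mathcal C$ violate poorness for $Y$, and let $\pi$ be the probability measure on $Y$ proportional to $\operatorname{mult}_y\mathcal C$. Its support has at least $D$ points, so it suffices to bound the affine span of $\mathcal C$.

Call a polynomial *small* if its degree is at most $L^{1/16}$. By Bézout's theorem, a small polynomial not vanishing on $\mathcal C$ has a zero set of $\pi$-measure at most $L^{-1/16}$.

Let $\operatorname{cl}(T)$ be the common zero set of the small polynomials vanishing on a finite set $T$. The small polynomials induce a space of dimension at most $|T|$ on $\operatorname{cl}(T)$. Counting monomials in algebraically independent coordinates gives $\dim\operatorname{cl}(T)\le17\log_L|T|$.

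Let $|Y|\le L^C$, and let $\varepsilon$ be small in terms of $C$. By amenability, $\pi^{*k}(z)\ge L^{-2\varepsilon k}$ for some $z$ and some bounded $k$. Given $y_1+\dots+y_k=z$, we decrease $j$ from $k$ to $0$ while maintaining
$$y_1+\dots+y_j+c\,\mathcal C\subseteq\operatorname{cl}(z-bY),\qquad j+b+c=k.$$
Initially $b=c=0$. If the inclusion survives replacing $y_j$ by $\mathcal C$, increase $c$. Otherwise increase $b$, which preserves the inclusion.

In the second case $y_j$ is a zero of a small polynomial which does not vanish on $\mathcal C$ and depends only on $b,c,y_1,\dots,y_{j-1}$. So each of the $2^k$ patterns of choices has probability at most $L^{-b/16}$, where $b$ is its final value. Some tuple therefore ends with $b\le33\varepsilon k$. We obtain
$$(k-b)\mathcal C\subseteq\operatorname{cl}(z-bY),\qquad\dim\operatorname{cl}(z-bY)\le17Cb<k-b.$$

For some $j<k-b$, the irreducible varieties $\overline{j\mathcal C}$ and $\overline{(j+1)\mathcal C}$ thus have the same dimension. Then $\overline{j\mathcal C}$ is invariant under the group $\Gamma$ generated by $\mathcal C-\mathcal C$. Hence $\operatorname{cl}(z-bY)$ contains a translate of $\Gamma$.

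If $\Gamma$ contains $r$ linearly independent vectors, it contains an $r$-dimensional grid of side $M=\lfloor\min(p,L^{1/17})\rfloor$. This grid imposes independent conditions on small polynomials. Thus $M^r\le L^{Cb}$, and $r=O(\ell)$. ∎

### 4.6. Relations in an amenable set

We first construct quotient maps of low degree. Consider the additive polynomials $\sum c_{jl}y_j^{p^l}$ over $\mathbf F(t)$, with $1\le j\le n$ and $1\le p^l\le D$. They form a space of dimension $\lesssim1$. For a subgroup $S\subseteq E$, let $r(S)$ be the rank of their evaluation on $\{\zeta(t):\zeta\in S\}$. Then
$$r(S)\le\dim_{\mathbf F_p}S=O(r(S)).\tag{3}$$

The first inequality is clear. For the second, specialise $t$ in an extension $\mathbf F'$ of $\mathbf F$ of bounded degree so that the $f_i(t)$ remain independent over $\mathbf F$. This embeds $S$ in $\mathbf F'^n$. The first $[\mathbf F':\mathbf F_p]=O(\ell)$ Frobenius powers of the coordinates therefore have rank $\dim_{\mathbf F_p}S$. They split into boundedly many blocks of $1+\lfloor\log_pD\rfloor$ consecutive powers, and each block has rank at most $r(S)$.

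Let $S$ have polynomial size. Choose a basis of those of the above polynomials that vanish on $S$. By Cramer's rule its coefficients can be taken in $\mathbf F[t]$, of degree $\lesssim D$. Evaluating this basis at $\zeta(t)$, and padding with zeros if needed, defines an additive map $\Phi_S:E\to\mathbf F[t]^N$ with $2\le N\lesssim1$. It has the following properties.

- Its values have degree $\lesssim D$.
- If $\zeta(\lambda)=0$, then $\Phi_S(\zeta)(\lambda)=0$.
- If $S'$ is a subgroup and $\Phi_S(S')$ spans a $K$-space of dimension $O(\ell)$, then $S'$ has polynomial size. Indeed $r(S')\le r(S)+O(\ell)$, and (3) applies.

In particular $\ker\Phi_S$ has polynomial size. Replacing $S$ by this kernel, we may regard $E/S$ as a subgroup of $\mathbf F[t]^N\subseteq K^N$.

**Lemma 4.8.** *Let $Y\subseteq E/S$ be amenable and $0<\eta<1/16$. Then $Y$ can be partitioned into $\lesssim L^\eta$ parts $Y'$, each of which is poor or meets at most $D^{-1/2}|Y'|$ cosets of some subgroup of polynomial size.*

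*Proof.* It suffices to find such a part of relative size at least $L^{-\eta}/2$ in any nonempty amenable set, and to iterate.

By Lemma 4.7(2), we can split the set into a poor remainder and pieces of $D$ points, the $i$-th piece lying in a coset of a subgroup $S_i$ of polynomial size. We may assume that the union $Y_1$ of the pieces contains at least half of the points.

Suppose that, for every subgroup of polynomial size, the cosets containing at least $D^{1/2}$ points of $Y_1$ cover a proportion less than $L^{-\eta}$ of $Y_1$. Sample $y_1,\dots,y_k$ uniformly and independently from $Y_1$, revealing first their pieces $i_1,\dots,i_k$ and then the points in reverse order.

If the sum is to take a prescribed value, $y_j$ must lie in a known coset of $S_{i_1}+\dots+S_{i_{j-1}}$. Let $p_j$ be the largest proportion of the piece $i_j$ in such a coset. Our assumption gives
$$\mathbb E(p_j\mid i_1,\dots,i_{j-1})\le D^{-1/2}+L^{-\eta}\le2L^{-\eta}.$$
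Each value of the sum thus has probability at most $(2L^{-\eta})^k$, for every bounded $k$. This contradicts amenability. ∎

**Proposition 4.9.** *Let $P\subseteq E$ be amenable and $\varepsilon>0$. There is a family $\mathcal W$ of $\lesssim L^\varepsilon$ subspaces of $\mathbf F^n$ of bounded dimension with the following property. For all but a proportion $L^{-1/2}$ of $\lambda\in\Lambda^d$, every $\zeta\in P$ with $\zeta(\lambda)=0$ lies in $W^s$ for some $W\in\mathcal W$.*

*Proof.* We may assume $\varepsilon<1/10$. Consider a random pair $(\lambda,\zeta)$ with $\zeta\in P$ and $\zeta(\lambda)=0$, where $\lambda$ is uniform on a subset of $\Lambda^d$ of density at least $L^{-1/2}$. We first find $W$ of bounded dimension with
$$\mathbb P(\zeta\in W^s)\gtrsim L^{-\varepsilon}.\tag{4}$$

Let $S$ be a subgroup of polynomial size, and let $u,u'\ge0$ be functions on $E/S$ with amenable supports and $\ell^2$ norms at most one. Put
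$$\mathcal Q=\mathbb E\sum_yu(y)u'(y+\zeta).$$
By Lemma 4.2(2), we can start with $S=0$ and $\mathcal Q\ge L^{-\varepsilon/2}$. When $S$ is enlarged, we replace $u,u'$ by their $\ell^2$ norms on the fibres. By Cauchy–Schwarz, this does not decrease $\mathcal Q$. In particular we may always assume $S=\ker\Phi_S$.

Partition both supports by Lemma 4.8, and restrict to a pair of parts carrying a proportion $\gtrsim L^{-2\eta}$ of $\mathcal Q$. Unless both parts are poor, enlarge $S$ so that one support shrinks by a factor $D^{1/2}$, and repeat. The number of steps is bounded independently of $\eta$. For small $\eta$ we end with two poor supports and $\mathcal Q\ge L^{-\varepsilon}$.

Let $Y$ be the union of these supports, and let $Y'\subseteq Y$ be nonempty. By Lemma 4.7(1), evaluating suitable monomials on $Y'$ gives a square matrix whose determinant is a nonzero polynomial in $t$ of degree $\lesssim D^2|Y'|$.

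Say that distinct points $y,y'$ *collide* at $\lambda$ if $y(\lambda)=y'(\lambda)$. If $c$ points of $Y'$ collide with other points of $Y'$ at $\lambda$, the matrix has corank at least $c/2$ there, so the determinant vanishes to order at least $c/2$. Hence some point of $Y'$ is involved in a collision for only a proportion $\lesssim D^2/L\lesssim L^{-3/4}$ of $\Lambda^d$.

We can therefore order $Y$ so that, for our random $\lambda$, each point collides with a later one with probability $\lesssim L^{-1/4}$. If $\zeta\notin S$, then $y$ and $y+\zeta$ collide at $\lambda$. Split the corresponding terms of $\mathcal Q$ according to which of the two points comes first. By Cauchy–Schwarz, they contribute $\lesssim L^{-1/8}$.

It follows that $\mathbb P(\zeta\in S)\gtrsim L^{-\varepsilon}$. The exceptional event of Lemma 4.6 has probability at most $L^{-1/4}$, and (4) follows.

Now construct $\mathcal W$ greedily. Let $N_\lambda$ be the number of relations at $\lambda$ that are not yet covered. As long as $\{\lambda:N_\lambda>0\}$ has density greater than $L^{-1/2}$, choose $\lambda$ uniformly in this set and $\zeta$ uniformly among its uncovered relations. Add the subspace given by (4). Each step reduces $\sum_\lambda\log(1+N_\lambda)$ by a proportion $\gtrsim L^{-\varepsilon}$, so there are $\lesssim L^\varepsilon$ steps. ∎

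### 4.7. Functions with no density increment

In this subsection, $0\le h\le L^a$ is a function on $\mathbf F^n$ satisfying the following hypothesis.

**Assumption 1.** *$\mathbb E\,h|\Phi|^2\lesssim\|\Phi\|_2^2$ for every $\Phi$ with amenable spectrum.*

A *window* is a function $\psi$ with $\|\psi\|_2=1$ and spectrum in an amenable set $H$. To it we attach
$$\mu=h|\psi|^2,\qquad m(B)=\sum_{\xi\in B}|\widehat{h\psi}(\xi)|^2.$$
A set $X$ is *separated* if the sets $\xi+H$, $\xi\in X$, are disjoint. The functions $\psi e_\xi$, $\xi\in X$, are then orthonormal.

By Assumption 1 and Cauchy–Schwarz, for amenable $B$,
$$\mathbb E\mu\lesssim1,\qquad m(\mathbf F^n)\lesssim L^a,\qquad m(B)\lesssim1,\qquad|\hat\mu(\xi)|^2\le m(\xi+H).\tag{5}$$
In particular,
$$\sum_{\xi\in X}|\hat\mu(\xi)|^2\lesssim1\quad\text{if $X$ is separated and amenable.}\tag{6}$$
The next lemma says that many almost independent sets cannot all come close to equality in (6).

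**Lemma 4.10.** *For every $\delta>0$ there are $k\ge2$ and $\kappa>0$, depending only on $a$ and $\delta$, for which the following situation is impossible.*

*We are given a window and a polynomial number of separated amenable sets $D_i$, with $M_i:=\sum_{D_i}|\hat\mu|^2\ge L^{-\kappa}$. An index $i$ is drawn from some distribution, and then $\xi\in D_i$ is drawn with probability $|\hat\mu(\xi)|^2/M_i$. Independent samples $(i_1,\xi_1),\dots,(i_k,\xi_k)$ satisfy:*

*(a) $\mathbb P(\xi_1\in B)\lesssim L^{-\delta}$ for every amenable $B$;*

*(b) for $l\le k$ and $1\le N\le L$, with $B_l=(H-H)+\sum_{j<l}(D_{i_j}-D_{i_j})$,*
$$\mathbb P\big(|D_{i_l}\cap(\xi_l+B_l)|>N\big)\lesssim L^\kappa N^{-1/2}.$$

*Proof.* Put $F_i=M_i^{-1}\sum_{\xi\in D_i}\hat\mu(\xi)e_\xi$ and $F=\mathbb E_iF_i$. Then $\mathbb E\mu F=1$. Also $\|\psi F_i\|_2^2\le L^\kappa$, so $\mathbb E\mu|F|^2\lesssim L^\kappa$. By Cauchy–Schwarz, the set $\Omega=\{|F|\ge L^{-\kappa}\}$ satisfies $\mathbb E\mu1_\Omega\gtrsim L^{-\kappa}$.

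Choose $k>4(a+2)/\delta$. Define
$$\Pi_0=1,\qquad N_l=\Pi_{l-1}^2L^{20\kappa k},\qquad\Pi_l=\Pi_{l-1}N_l,$$
and take $\kappa$ so small that $\Pi_k\le L$. In particular $\kappa k\le1/20$.

Given $i_1,\dots,i_l$, split $F_{i_l}=G_l+R_l$, where $G_l$ retains the frequencies $\xi$ with $|D_{i_l}\cap(\xi+B_l)|\le N_l$. Put $\Phi_l=G_1\cdots G_l$, and let $Q_l$ be its average over the indices, with $\Phi_0=Q_0=1$.

A frequency has at most $\Pi_l$ representations as a sum of frequencies of $\psi,G_1,\dots,G_l$. Indeed, there are at most $N_l$ choices for the last summand, then at most $N_{l-1}$ for the previous one, and so on. Hence
$$\|\psi\Phi_l\|_2^2\le\Pi_lL^{\kappa k}.$$
By (b), the mean of $\|\psi R_l\|_2^2$ is $\lesssim L^{2\kappa}N_l^{-1/2}$. Both $\Phi_{l-1}$ and $R_l$ have amenable spectrum. Cauchy–Schwarz and Assumption 1 therefore give
$$\big|\mathbb E\mu1_\Omega F^{-l}(Q_l-Q_{l-1}F)\big|\lesssim L^{\kappa k}\big(\Pi_{l-1}L^{\kappa k+2\kappa}N_l^{-1/2}\big)^{1/2}\le L^{-2\kappa k}.$$
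Summing over $l$ and using (5), we get
$$L^{-\kappa}\lesssim|\mathbb E\mu1_\Omega F^{-k}Q_k|\lesssim L^{\kappa k+a/2}\|\psi Q_k\|_2.\tag{7}$$

Let $\pi$ be the law of $\xi_1$. By (a) and Proposition 4.5, $\rho(\pi)\lesssim L^{-\delta/2}$. Fix $i_1,\dots,i_k$, put $B=(H-H)+\sum_jD_{i_j}$, and let $\Phi_k'$ be an independent copy of $\Phi_k$.

By the same count of representations, the projection of $\psi\Phi_k'$ to the spectrum of $\psi\Phi_k$ has mean square norm at most $\Pi_kL^{\kappa k}\pi^{*k}(B)$. Lemma 4.2(4) gives $\pi^{*k}(B)\lesssim L^{-\delta k/2}$. Averaging $\langle\psi\Phi_k,\psi\Phi_k'\rangle$, we obtain
$$\|\psi Q_k\|_2^2\lesssim\Pi_kL^{\kappa k-\delta k/4}.$$
With (7), this gives $\delta k/4\le a+2$, a contradiction. ∎

A *cell system* consists of a window and disjoint sets $C_j$, all contained in translates of a single amenable set.

**Proposition 4.11.**

1. *Every cell system satisfies $\sum_jm(C_j)^{3/2}\lesssim1$.*
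2. *For every $\delta>0$ there is $\kappa>0$, depending only on $a$ and $\delta$, such that $\sum_jm(C_j)^{3/2}\lesssim L^{-\kappa}$ whenever all $m(C_j)\le L^{-\delta}$.*

*Proof.* Let $\theta\ge0$ be least such that the sum is always $\lesssim L^\theta$. It exists by (5). Consider a system whose sum is $\gtrsim L^{\theta-\kappa}$, where $0<\kappa<1$, and whose cells have mass $\lesssim L^{-\delta}$. We allow $\delta=0$, which is no restriction.

Cells of mass less than $L^{-2a-4}$ are negligible. We may thus keep $M$ cells with masses in $[\sigma^2,2\sigma^2]$, where $M\sigma^3\gtrsim L^{\theta-\kappa}$. Write $C_j\subseteq\xi_j+B$ with $B$ amenable.

*From cells to single frequencies.* Take a random $u$ with $\mathbb E\varphi_u\ge L^{-\kappa}$ on $B$, as in Lemma 4.2(2). Let $\chi$ be a uniformly random translate of $\sum_yu(y)e_y$. Then $\|\chi\|_2=1$ and $\mathbb E_\chi\|\psi\chi\|_2^2=1$. By Parseval's identity,
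$$m(C_j)\le L^{2\kappa}\,\mathbb E_\chi|\langle h\psi\chi,\chi e_{\xi_j}\rangle|^2.\tag{8}$$
All the functions $\chi$ and $\psi\chi$ have spectrum in one amenable set $H_1$.

Choose a maximal set $J$ of indices for which the sets $\xi_j+H_1$ are disjoint. Merge each remaining cell $C_i$ into a cell $C_j$ with $j\in J$ and $\xi_i-\xi_j\in H_1-H_1$. This gives a cell system. If its $j$-th cell consists of $n_j$ old ones, then $\sum n_j^{3/2}\lesssim L^\theta\sigma^{-3}\lesssim L^\kappa M$. Hölder's inequality gives $|J|\gtrsim L^{-2\kappa}M$.

Sum (8) over $J$, select a suitable $\chi$, and polarise the product of $\psi\chi/\|\psi\chi\|_2$ with $\overline\chi$. We get a new window, with spectrum in $H_1$, for which
$$\sum_{j\in J}|\hat\mu(\xi_j)|^2\gtrsim L^{-4\kappa}M\sigma^2.$$
We use this window from now on. There are $\tau\ge L^{-3\kappa}\sigma$ and a separated set $X$, on which $\tau\le|\hat\mu|\le2\tau$, with $|X|\tau^2\gtrsim L^{-4\kappa}M\sigma^2$. The sets $\xi+H_1$, $\xi\in X$, form a cell system. Consequently
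$$L^{\theta-8\kappa}\lesssim|X|\tau^3\lesssim L^\theta,\qquad\tau\lesssim L^{5\kappa}\sigma\lesssim L^{5\kappa-\delta/2}.\tag{9}$$

*Few points have many neighbours.* For amenable $B'$ and $N\ge1$,
$$\#\{\xi\in X:|X\cap(\xi+B')|>N\}\lesssim L^\theta\tau^{-3}N^{-1/2}.\tag{10}$$
To see this, take a maximal collection of such points $\xi$ with disjoint sets $\xi+B'$. Enlarge the sets $X\cap(\xi+B')$ to disjoint subsets $X_j$ of $X$ which cover all the points being counted and lie in translates of $B'\cup(B'-B')$. The cells $X_j+H_1$ give $\sum|X_j|^{3/2}\lesssim L^\theta\tau^{-3}$. Since every $|X_j|>N$, this proves (10).

*Large amenable subsets.* Let $X'\subseteq X$ contain at least half of the points. We use the standard energy bound for large spectra [17]. With $F=\sum_{\xi\in X'}(\hat\mu(\xi)/|\hat\mu(\xi)|)e_\xi$, we have
$$\tau|X'|\le\mathbb E\mu F\lesssim\|\mu\|_\infty^{1/2k}\|F\|_{2k}\le\|\mu\|_\infty^{1/2k}\|1_{X'}\|_{(k)}.$$
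Since $\|\mu\|_\infty$ is polynomial, $\rho(1_{X'})\gtrsim\tau|X|$.

Take $B'$ from Proposition 4.5, and let $N=\max_{\xi\in X'}|X'\cap(\xi+B')|$. Summing (10) over the thresholds up to $N$ gives
$$L^{-\kappa}\tau^2|X|^2\lesssim\sum_{\xi\in X'}|X'\cap(\xi+B')|\lesssim L^\theta\tau^{-3}N^{1/2}.$$
By (9), it follows that $N\tau^2\gtrsim L^{2\theta-34\kappa}$. But $N\tau^2\lesssim1$ by (6), so $\theta\le17\kappa$. If $\theta$ were positive, we could take $\kappa$ arbitrarily small. Hence $\theta=0$, which proves (1).

Now let $\delta>0$. By what precedes, we can greedily cover half of $X$ by a family of disjoint $\kappa$-amenable sets, each of size at least $L^{-35\kappa}\tau^{-2}$. Lemma 4.4 gives amenable subsets $D_i$ with $M_i\ge L^{-41\kappa}$, whose union has $\gtrsim L^{-14\kappa}\tau^{-3}$ points.

Draw $i$ with probability proportional to $M_i$. The frequency $\xi$ of Lemma 4.10 is then uniform on this union up to a factor $4$. By (6) and (9), the probability in (a) is $\lesssim L^{14\kappa}\tau\lesssim L^{19\kappa-\delta/2}$. By (10), the probability in (b) is $\lesssim L^{14\kappa}N^{-1/2}$. For $\kappa$ small in terms of $a$ and $\delta$, this contradicts Lemma 4.10 applied with $\delta/4$. This proves (2). ∎

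### 4.8. Choice of the window

We return to the set $A$. Let $-a_0$ be the supremum of $\lim\log_L\mathbb E1_A|\psi|^2$ over all windows. Then $0\le a_0\le a$, and $h=L^{a_0}1_A$ satisfies Assumption 1.

We fix the constants in the following order.

- Let $k,\kappa$ be given by Lemma 4.10 for $\delta=1/200$, with $\kappa\le1/200$.
- Let $\kappa'$ be given by Proposition 4.11(2) for the threshold $L^{-\kappa/2}$.
- Choose $\gamma>0$ with $36\gamma<\kappa'$ and $48\gamma<\kappa$.

Start with a window $\psi$ such that $\mathbb Eh|\psi|^2\ge L^{-\gamma}$.

*Shrinking the spectrum.* Suppose that $H'\subseteq H$ and $m(H')\ge\beta m(H)$. Let $\psi'$ be the normalised projection of $h\psi$ to the frequencies in $H'$. By Cauchy–Schwarz, $m(H')\le\mathbb Eh|\psi|^2\cdot\mathbb Eh|\psi'|^2$ and $m(H)\ge(\mathbb Eh|\psi|^2)^2$. Thus
$$\mathbb Eh|\psi'|^2\ge\beta\,\mathbb Eh|\psi|^2.\tag{11}$$

*Passing to a subspace.* Let $0<\eta\le\gamma$. Call a coset of a subspace *rich* if it contains more than $L^\gamma$ points of $H$.

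Suppose that the rich cosets of some $W$ of bounded dimension carry a proportion at least $L^{-\eta}$ of $m(H)$. Apply (11) to that part of $H$. Then restrict to a coset $U$ of $W^\perp$ maximising $\mathbb E_Uh|\psi'|^2/\mathbb E_U|\psi'|^2$, and renormalise. The size of the spectrum drops by a factor $L^\gamma$, while $\mathbb Eh|\psi|^2$ drops by a factor at most $L^\eta$.

Assumption 1 persists on $U$. Indeed, extending a function by zero replaces its spectrum in $\mathbf F^n/W$ by the inverse image, which is again amenable.

The number of possible repetitions is bounded independently of $\eta$. Choose $\eta$ so that the total loss is at most $L^\gamma$. Identify the final affine space with $\mathbf F^n$, where $n$ still tends to infinity. Now $\mathbb Eh|\psi|^2\ge L^{-2\gamma}$, and the rich cosets of any subspace of bounded dimension carry less than $L^{-\eta}m(H)$.

*Removing relations.* Apply Proposition 4.9, with $P=(2H-2H)^s$ and $\varepsilon=\eta/2$, to each of the following systems:

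- for every $l\le k$, the functions $1$, $1/t_j$, $1/(1+t_j)$ with $j\le l$, multiplied by their common denominator;
- the polynomials $t_1t_2,\ t_2t_3,\ t_3t_1,\ t_1,\ t_2,\ t_3$.

Let $\mathcal W$ be the union of the resulting families. Deleting from $H$ the rich cosets of all $W\in\mathcal W$ costs a proportion $o(1)$ of $m(H)$.

On the remaining points, join two when their difference lies in some $W\in\mathcal W$. This graph has maximum degree $\lesssim L^{2\gamma}$. Apply (11) to the heaviest class of a greedy colouring. We obtain our final window, again denoted by $(\psi,H)$, with
$$\hat\mu(0)\gtrsim L^{-4\gamma},\qquad(H-H)\cap W=\{0\}\quad\text{for all }W\in\mathcal W.\tag{12}$$

Call $(\lambda_1,\dots,\lambda_l)$ *regular* if, in every relation
$$\zeta_0+\sum_{j\le l}\big(\zeta_j/\lambda_j+\zeta_j'/\lambda_j'\big)=0$$
with entries in $2H-2H$, all entries belonging to $H-H$ are zero. By (12), for each $l\le k$, all but a proportion $L^{-1/2}$ of $\Lambda^l$ is regular.

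### 4.9. End of the proof

Put $\tau=L^{-1/100}$ and $\mathcal L=\{\xi:|\hat\mu(\xi)|\ge\tau\}$.

**Lemma 4.12.** *For at least three quarters of the $\lambda\in\Lambda$, there is no $\xi\ne0$ with both $\xi$ and $\lambda\xi$ in $\mathcal L$.*

*Proof.* By Proposition 4.11(1), a maximal separated subset of $\mathcal L$ has $\lesssim\tau^{-3}$ points. So $\mathcal L$ is covered by that many translates of $H-H$.

If the lemma fails, there are two such translates and a set $\Lambda_1\subseteq\Lambda$ of density $\gtrsim\tau^6$ with the following property. For each $\lambda\in\Lambda_1$ there is a nonzero $\xi\in\mathcal L$ in the first translate such that $\lambda\xi\in\mathcal L$ lies in the second.

For $\lambda_1,\lambda_2,\lambda_3\in\Lambda_1$, denote these frequencies by $\xi_i$ and $\xi_i^*=\lambda_i\xi_i$. Then
$$\sum_{\rm cyc}\big(\lambda_1\lambda_2(\xi_1-\xi_2)+\lambda_3(\xi_1^*-\xi_2^*)\big)=\sum_{\rm cyc}(\lambda_2-\lambda_3)(\lambda_1\xi_1-\xi_1^*)=0.$$
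The six differences on the left lie in $2H-2H$. Since $\tau^{18}=L^{-0.18}$, for at least half of the triples in $\Lambda_1^3$ they lie in a common $W\in\mathcal W$.

Fixing $\lambda_2,\lambda_3$ and $W$, we find $\gtrsim L^{1-\gamma}\tau^6$ values of $\lambda_1$ with $\xi_1\in\xi_2+W$ and $\xi_1^*\in\xi_2^*+W$. Each coset of $W$ is amenable, and it is separated by (12). By (6), it contains $\lesssim\tau^{-2}$ points of $\mathcal L$. The pair $(\xi_1,\xi_1^*)$ determines $\lambda_1$. Hence $L^{1-\gamma}\tau^6\lesssim\tau^{-4}$, which is false. ∎

The function $\mu$ is supported on $A$. For $\lambda\in\Lambda$, it follows that
$$\sum_\xi\hat\mu(\xi)\hat\mu(\lambda\xi)\hat\mu(\lambda'\xi)=q^{-n}\,\mathbb E\mu^3.$$
The right-hand side is smaller than any fixed power of $1/L$, whereas the term $\xi=0$ is $\gtrsim L^{-12\gamma}$.

Put $c=|\hat\mu|1_{\mathbf F^n\setminus\mathcal L}$. By Lemma 4.12 and the symmetry $\lambda\mapsto1/\lambda$, there is a set $\Lambda_0\subseteq\Lambda$ of at least $L/4$ regular ratios for which
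$$\Sigma_\lambda:=\sum_\xi c(\xi)\,|\hat\mu(\lambda\xi)|\,|\hat\mu(\lambda'\xi)|\gtrsim L^{-12\gamma}.\tag{13}$$
For $\lambda\in\Lambda_0$, put $E_\lambda=\{\zeta/\lambda+\zeta'/\lambda':\zeta,\zeta'\in H\}$. This set is amenable. By regularity it is separated, and each of its points has a unique such representation.

**Lemma 4.13.** *For every $\lambda\in\Lambda_0$ there is $\omega$ with $\sum_{\xi\in\omega-E_\lambda}c(\xi)^2\ge L^{-\kappa}$.*

*Proof.* Denote the sum by $C(\omega)^2$, and put $v=|\widehat{h\psi}|$. Insert the bound $|\hat\mu(\xi)|\le\sum_{\zeta\in H}v(\xi+\zeta)|\hat\psi(\zeta)|$ in the last two factors of (13). Substitute $\omega=\xi+\zeta/\lambda+\zeta'/\lambda'$, and apply Cauchy–Schwarz in $(\zeta,\zeta')$. This gives
$$\Sigma_\lambda\le\sum_\omega C(\omega)V(\omega)V'(\omega),$$
where
$$V(\omega)^2=\sum_{\zeta'}|\hat\psi(\zeta')|^2\,v\big(\lambda(\omega-\zeta'/\lambda')\big)^2,$$
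and $V'$ is defined by exchanging $\lambda$ and $\lambda'$.

Let $B=H-E_\lambda$. Successively choose $\omega_j$ maximising $C$ among the frequencies not yet used, and let $\Omega_j$ consist of the unused frequencies in $\omega_j+B-B$. The $\Omega_j$ partition the frequencies, and the sets $\omega_j+B$ are disjoint.

By Jensen's inequality and Proposition 4.11(1),
$$\sum_j\|V1_{\Omega_j}\|_2^3\le\sum_{\zeta'}|\hat\psi(\zeta')|^2\sum_jm\big(\lambda(\Omega_j-\zeta'/\lambda')\big)^{3/2}\lesssim1,$$
and likewise for $V'$. Hölder's inequality now gives
$$\sum_jC(\omega_j)^3\gtrsim\Sigma_\lambda^3\gtrsim L^{-36\gamma}.$$

Since $E_\lambda$ is separated, $C(\omega_j)^2\le m(\omega_j+B)$. By Proposition 4.11(2), the indices with $m(\omega_j+B)\le L^{-\kappa/2}$ contribute $\lesssim L^{-\kappa'}$, which is negligible. By Proposition 4.11(1), there are $\lesssim L^{3\kappa/4}$ other indices. One of them has $C(\omega_j)^2\gtrsim L^{-24\gamma-\kappa/2}$, and $24\gamma<\kappa/2$. ∎

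For $\lambda\in\Lambda_0$, let $D_\lambda=(\omega-E_\lambda)\setminus\mathcal L$, with $\omega$ given by Lemma 4.13. These sets are separated and amenable, and $M_\lambda\ge L^{-\kappa}$. We check the conditions of Lemma 4.10, with $\lambda$ uniform in $\Lambda_0$.

*Condition (b).* If $(\lambda_1,\dots,\lambda_l)$ is regular, then $D_{\lambda_l}\cap(\xi+B_l)=\{\xi\}$ for every $\xi\in D_{\lambda_l}$. The probability in (b) is therefore at most $4^lL^{-1/2}\lesssim N^{-1/2}$.

*Condition (a).* Let $B$ be amenable, and put $G_\lambda=M_\lambda^{-1}\sum_{\xi\in D_\lambda\cap B}\hat\mu(\xi)e_\xi$ and $G=\mathbb E_\lambda G_\lambda$. By Assumption 1,
$$\mathbb P(\xi_1\in B)=\mathbb E\mu G\lesssim\|\psi G\|_2.$$
If $(\lambda_1,\lambda_2)$ is regular, at most one pair in $D_{\lambda_1}\times D_{\lambda_2}$ has its difference in $H-H$. In that case $|\langle\psi G_{\lambda_1},\psi G_{\lambda_2}\rangle|\le\tau^2L^{2\kappa}$. For any other pair, this inner product is at most $L^\kappa$ in absolute value. Hence
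$$\mathbb P(\xi_1\in B)\lesssim\big(\tau^2L^{2\kappa}+L^{\kappa-1/2}\big)^{1/2}\lesssim L^{-1/200}.$$

Both conditions hold, contrary to Lemma 4.10. Theorem 2.1 is proved. ∎

## 5. How sharp are these bounds?

### 5.1. The field and the dimension

The hypothesis $q>2$ is necessary, since the complement of a hyperplane in $\mathrm{PG}(n,2)$ is a cap.

The product of $k$ elliptic paraboloids is a cap of $q^{2k}$ points in $\mathbf F_q^{3k}$. Hence $n_0(k,1)>3k$.

### 5.2. The number of avoided ratios

In a fixed dimension, the bound $(q-2)^\varepsilon$ cannot be replaced by $q^{o(1)}$. This follows from Behrend's construction [2].

**Proposition 5.1.** *For fixed $n$ and all large primes $p$, some subset of $\mathbf F_p^n$ with at least $p^{n-1}$ points avoids at least $\lfloor p^{1/(10n)}\rfloor$ ratios.*

*Proof.* Put $M=\lfloor p^{1/(10n)}\rfloor$ and $N=\lfloor p^{1/4}/(M+1)\rfloor$. Some sphere contains at least $N^{4n-2}/(4n)$ points of $\{0,\dots,N-1\}^{4n}$, and this number exceeds $p^{n-1}$ for large $p$. Map these points to $\mathbf F_p^n$ by reading each block of four coordinates as digits in base $(M+1)N$.

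For $1\le\lambda\le M$, the equation $x+\lambda y=(1+\lambda)z$ involves no carries and no reduction modulo $p$. It therefore holds for the vectors of digits, and strict convexity of the ball forces $x=y=z$. ∎

### 5.3. An open question

Our argument proceeds by contradiction along a sequence of fields and gives no numerical value of $n_0$.

**Question.** What is the order of growth of the least admissible $n_0(k,1)$? Does the conjecture of Ihringer and Verstraëte already hold for $n=4$?

## Conclusion

Over every finite field with more than two elements, caps of $\mathrm{PG}(n,q)$ have fewer than $q^{n-k}$ points as soon as $n$ exceeds a threshold depending only on $k$. This gives the Ihringer–Verstraëte conjecture in large dimension, with an arbitrarily large saving in the exponent. As in the work of Kelley and Meka [11] on progressions, the counting takes place after all density increments have been exhausted. Here the generic behaviour of the ratio makes the bound uniform in the field.

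## References

[1] M. Bateman and N. H. Katz. New bounds on cap sets. *J. Amer. Math. Soc.* 25, 2012.

[2] F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Nat. Acad. Sci. USA* 32, 1946.

[3] J. Bierbrauer and Y. Edel. Large caps in projective Galois spaces. Survey, 2010.

[4] J. Blasiak, T. Church, H. Cohn, J. A. Grochow, E. Naslund, W. F. Sawin and C. Umans. On cap sets and the group-theoretic approach to matrix multiplication. *Discrete Anal.*, 2017:3.

[5] E. Croot, V. F. Lev and P. P. Pach. Progression-free sets in $\mathbb Z_4^n$ are exponentially small. *Ann. of Math.* 185, 2017.

[6] Z. Dvir, S. Kopparty, S. Saraf and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. *SIAM J. Comput.* 42, 2013.

[7] J. S. Ellenberg and D. Gijswijt. On large subsets of $\mathbb F_q^n$ with no three-term arithmetic progression. *Ann. of Math.* 185, 2017.

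[8] J. W. P. Hirschfeld and J. A. Thas. Arcs, caps and generalisations in a finite projective space. arXiv:2503.06243, 2025.

[9] M. Hochster and C. Huneke. Comparison of symbolic and ordinary powers of ideals. *Invent. Math.* 147, 2002.

[10] F. Ihringer and J. Verstraëte. Large $(k;r,s;n,q)$-sets in projective spaces. arXiv:2211.04329, 2022.

[11] Z. Kelley and R. Meka. Strong bounds for 3-progressions. *Proc. 64th IEEE FOCS*, 2023.

[12] R. Lazarsfeld. *Positivity in Algebraic Geometry I*. Springer, 2004.

[13] J. Leng and L. Milićević. Structure of sets with tightly controlled energy. arXiv:2612.23514, 2026.

[14] R. Meshulam. On subsets of finite abelian groups with no 3-term arithmetic progressions. *J. Combin. Theory Ser. A* 71, 1995.

[15] M. Mustaţă and K. Schwede. A Frobenius variant of Seshadri constants. *Math. Ann.* 358, 2014.

[16] P. Philippon. Lemmes de zéros dans les groupes algébriques commutatifs. *Bull. Soc. Math. France* 114, 1986.

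[17] I. D. Shkredov. On sets of large trigonometric sums. *Izv. Math.* 72, 2008.

[18] T. Tao. Sumset and inverse sumset theory for Shannon entropy. *Combin. Probab. Comput.* 19, 2010.
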